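# Plane sections in Cayley–Salmon form and cubic forms in seven variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Schinzel's hypothesis implies the Hasse principle for non-singular cubic forms over $\mathbb Q$ in seven or more variables. Without that hypothesis, we show that a non-singular cubic form in six variables represents every rational number satisfying finitely many local conditions. The points are found on plane cubics in Cayley–Salmon form. We use a descent via 3-isogeny and the recently announced Selmer converse theorem.

## 1. Introduction

**1.1.** Cubic surfaces with a Galois invariant pair of Steiner trihedra may be written in terms of norm forms. A.-S. Elsenhans and J. Jahnel [EJ] made this into an explicit construction. They used it to realize Galois actions on the 27 lines, among them the one leading to the largest Brauer group.

Behind such investigations stands the question of when a cubic hypersurface has a rational point. From dimension three on, the Brauer group gives no obstruction. One therefore expects the Hasse principle for every non-singular cubic form in $n\ge5$ variables.

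**1.2.** For general forms over $\mathbb Q$, the published results rest on the circle method. D. R. Heath-Brown [HB1] treated $n\ge10$ and C. Hooley [Ho1] treated $n=9$. Hooley [Ho2] later reached $n=8$, assuming the Riemann hypothesis for certain Hasse–Weil $L$-functions. For singular forms in ten variables, see [BBGW].

A second approach uses pencils of curves of genus one [CSS]. Among cubic forms, it has been applied to diagonal ones [HB2, SD], under hypotheses on elliptic curves. J.-L. Colliot-Thélène and A. N. Skorobogatov [CSk] observed that the Selmer converse theorem can replace the finiteness of Tate–Shafarevich groups in this method.

In this article, the second approach is applied to arbitrary non-singular forms.

**1.3. Theorem.** *Assume Schinzel's hypothesis. Let $F$ be a non-singular cubic form over $\mathbb Q$ in $n\ge7$ variables having a non-trivial zero over every $\mathbb Q_p$. Then $F$ has a non-trivial rational zero.*

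In the following result, Schinzel's hypothesis is not assumed.

**1.4. Theorem.** *Let $F$ be a non-singular cubic form over $\mathbb Q$ in at least six variables. There are $c\in\mathbb Q^*$ and a finite set $\Sigma$ of primes such that $F(x)=t$ has a rational solution for every $t\in\mathbb Q^*$ with $t/c\in\mathbb Q_p^{*3}$ for all $p\in\Sigma$. In particular, $F$ represents, over $\mathbb Q$, all the integers in some arithmetic progression.*

**1.5. Remarks.** i) Both proofs use Theorem 2.6, which at present is available in preprint form.

ii) The expectation in 1.1 is not settled here. Theorem 1.3 is conditional and omits $n=5,6$. Theorem 1.4 falls short of the Hasse principle for $F(x)=tw^3$ at the primes in $\Sigma$.

**1.6.** Fix a line $L$. Among the planes through $L$, we consider those on which $F$ takes the shape
$$\mathrm N(\theta+\mu\zeta)+d\zeta^3,$$
for $\mathrm N$ the norm of one fixed cubic field. For $n=7$, they are parametrized by a del Pezzo surface of degree four. The Jacobians of all these plane cubics have a 3-isogeny with the same kernel. Hence, their Selmer groups lie in one cohomology group and can be controlled.

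The way we shrink Selmer groups by auxiliary primes follows [CSS, SD, MR]. The use of [HM] in place of Schinzel's hypothesis follows [HW].

## 2. Plane cubics in Cayley–Salmon form

**2.1. Notation.** Fix a cubic number field $A$ of discriminant $\delta$, such that neither $\delta$ nor $-3\delta$ is a square. Put $K=\mathbb Q(\sqrt\delta)$, and let $\omega$ be a primitive third root of unity.

Let $B$ be a cubic étale algebra over a field $k\supseteq\mathbb Q$, and $B^0$ its subspace of trace zero. For $\mu,d\in k$, we always write
$$s:=d+\mu^3 .$$
If $ds\ne0$, denote by $C_B(\mu,d)\subset\mathbf P(B^0\oplus k)$ the curve
$$\mathrm N_B(\theta+\mu\zeta)+d\zeta^3=0 .$$

**2.2.** Over $\bar k$, write $\theta=(x+y,\ \omega x+\omega^2y,\ \omega^2x+\omega y)$. The equation becomes
$$x^3+y^3-3\mu xy\zeta+s\zeta^3=0. \tag{1}$$
This curve is non-singular. The group $A_3$, permuting the coordinates of $\theta$, acts without fixed points and hence by translations.

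Let $M$ be $A_3$, twisted by the quadratic character of $K$. A class $\eta\in H^1(k,M)$ determines a cubic étale algebra $B_\eta$ of discriminant $\delta$, with $B_0=k\times(K\otimes k)$. The curve $E:=C_{B_0}(\mu,d)$ has a rational point on $\zeta=0$. Thus, it is an elliptic curve containing $M$. The $E$-torsor defined by $\eta$ is $C_{B_\eta}(\mu,d)$.

Fix $\xi\in H^1(\mathbb Q,M)$ with $B_\xi=A$. Then $\xi\ne0$. The Cartier dual $M^*$ is $\mathbb Z/3\mathbb Z$, twisted by the character of $\mathbb Q(\sqrt{-3\delta})$.

**2.3. Definition.** For $\mu,d\in\mathbb Q_p$ with $ds\neq0$, put
$$W_p(\mu,d):=\{\eta\in H^1(\mathbb Q_p,M)\mid C_{B_\eta}(\mu,d)(\mathbb Q_p)\ne\emptyset\}.$$
This is the local condition for the Selmer group of the isogeny $E\to E/M$. It is locally constant in $(\mu,d)$ and unchanged under $(\mu,d)\mapsto(\lambda\mu,\lambda^3d)$.

**2.4. Lemma.** *Let $p\nmid6\delta$ and $\mu,d\in\mathbb Z_p$. Write $W_p=W_p(\mu,d)$ and $H^1=H^1(\mathbb Q_p,M)$.*

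a) *If $p\nmid s$, or $-3\delta$ is a non-residue, then $W_p\subseteq H^1_{\rm ur}$.*

b) *If $p\nmid d$, or $\delta$ is a non-residue, then $W_p\supseteq H^1_{\rm ur}$.*

c) *Let $\delta$ be a residue. If $p\mid d$ and $p\nmid\mu$, or if $\nu_p(d)=1$ and $p\equiv2\pmod 3$, then $W_p=0$.*

d) *Let $-3\delta$ be a residue. If $p\mid s$ and $p\nmid\mu$, or if $\nu_p(s)=1$ and $p\equiv2\pmod 3$, then $W_p=H^1$.*

**Proof.** a) Ramified classes exist only if $-3\delta$ is a residue. They correspond to the fields $\mathbb Q_p(\sqrt[3]b)$ with $\nu_p(b)=1$. The curve is then
$$bx^3+b^2y^3-3b\mu xy\zeta+s\zeta^3=0. \tag{2}$$
For $p\nmid s$, the valuations of the three pure terms are distinct modulo 3. That of the mixed term is at least their mean. Hence, there is no solution.

b) Non-zero unramified classes exist only if $\delta$ is a residue. For $p\nmid d$, the reduction of (1) is non-singular or an irreducible nodal cubic. Every unramified twist has a smooth $\mathbb F_p$-point, and this point lifts.

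c) For $\eta\ne0$, the algebra $B_\eta$ is a field. A point on the curve yields an element of norm $-d$ and trace $3\mu$. In the first case, this element lies in the maximal ideal although its trace is a unit. In the second case, $B_\eta$ is unramified, whence $3\mid\nu_p(d)$. Both are impossible.

d) The unramified classes are covered by b). Divide (2) by $b$ and reduce. One finds $x^3-3\mu xy\zeta+(s/b)\zeta^3=0$. If $p\nmid\mu$, there is a smooth point with $x=\zeta=1$. Otherwise, $s/b$ is a unit and a cube, and there is a smooth point with $y=0$. $\square$

**2.5. Definition.** A *local structure* $\mathscr W$ is a family of subgroups $W_p\subseteq H^1(\mathbb Q_p,M)$, equal to $H^1_{\rm ur}$ for almost all $p$. It defines a Selmer group $\mathrm{Sel}\subseteq H^1(\mathbb Q,M)$. The orthogonal complements of the $W_p$ define $\mathrm{Sel}^*\subseteq H^1(\mathbb Q,M^*)$.

We call $\mathscr W$ *minimal* if $\mathrm{Sel}=\langle\xi\rangle$ and $\mathrm{Sel}^*=0$.

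**2.6. Theorem** (Selmer converse, [OA]). *Let $E$ be an elliptic curve over $\mathbb Q$ whose $3^\infty$-Selmer group has corank at most one. Then the Tate–Shafarevich group $\mathrm{Sha}(E)$ is finite.*

See [BT] for an exposition. For Theorem 1.4, only curves with $j=0$ are needed. There, the essential case of corank one is also given by [FW], together with the theorems of Gross–Zagier and Kolyvagin.

**2.7. Proposition.** *Let $\mu,d\in\mathbb Q$ with $ds\ne0$. If the structure $(W_p(\mu,d))_p$ is minimal, then $C_A(\mu,d)$ has a rational point.*

**Proof.** The groups $\mathrm{Sel}$ and $\mathrm{Sel}^*$ are the Selmer groups of $E\to E/M$ and of the dual isogeny. Hence, the 3-Selmer group of $E$ has dimension at most one. By Theorem 2.6, $\mathrm{Sha}(E)$ is finite.

The Cassels pairing shows that $\mathrm{Sha}(E)[3]$ has even dimension. As a quotient of the 3-Selmer group, it must vanish. Since $\xi\in\mathrm{Sel}$, the class of $C_A(\mu,d)$ lies in this group. $\square$

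**2.8. Lemma.** *Let $\mathscr W$ be a local structure with $\xi\in\mathrm{Sel}$. Let $\mathscr P$ and $\mathscr P^*$ be sets of primes modulo which $\delta$, respectively $-3\delta$, is a residue. Assume the following.*

i) *For every $\eta\in\mathrm{Sel}\setminus\langle\xi\rangle$, infinitely many $q\in\mathscr P$ satisfy $\xi_q=0$ and $\eta_q\ne0$.*

ii) *Every non-zero $\eta\in\mathrm{Sel}^*$ satisfies $\eta_q\neq0$ for infinitely many $q\in\mathscr P^*$.*

*Then $\mathscr W$ becomes minimal upon replacing $W_q$ by $0$ at finitely many $q\in\mathscr P$, and by $H^1(\mathbb Q_q,M)$ at finitely many other $q\in\mathscr P^*$. All these primes may be chosen arbitrarily large.*

**Proof.** By the Greenberg–Wiles formula [NSW, 8.7.9], $\dim\mathrm{Sel}-\dim\mathrm{Sel}^*$ changes by the same amount as $\dim W_q$.

Choose a large $q$ as in i) and replace $H^1_{\rm ur}$ by $0$. Then $\dim\mathrm{Sel}$ drops by one and $\xi$ survives. Consequently, $\mathrm{Sel}^*$ is unchanged. Repeat this until $\mathrm{Sel}=\langle\xi\rangle$.

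Next, choose a large $q$ as in ii) and replace $H^1_{\rm ur}$ by $H^1$. Then $\dim\mathrm{Sel}^*$ drops by one and $\mathrm{Sel}$ is unchanged. Repeat this until $\mathrm{Sel}^*=0$. $\square$

## 3. Pencils

**3.1.** We use Schinzel's hypothesis through the following consequence [CSw, Proposition 4.1].

Let $P_1,\dots,P_r\in\mathbb Q[\tau]$ be distinct, monic and irreducible. Let $S$ be a finite set of primes containing those in the denominators and those up to $\sum\deg P_i$. Then there are arbitrarily large $\tau\in\mathbb Z[1/S]$, arbitrarily close to given $\tau_p\in\mathbb Q_p$ for $p\in S$, such that each $P_i(\tau)$ is an $S$-unit times a prime $\ell_i\notin S$.

**3.2. Proposition.** *Assume Schinzel's hypothesis. Let $\mu,d\in\mathbb Q[\tau]$ be such that $d$ and $s$ are non-constant and coprime. Let $\mathscr W$ be a local structure with $\xi\in\mathrm{Sel}$. Suppose that each $W_p$ is of the form $W_p(\mu(\tau_p),d(\tau_p))$ for some $\tau_p\in\mathbb Q_p$.*

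*Let $R\subset N$ be Galois number fields such that $\omega\in R$, $\sqrt\delta\in N\setminus R$, and all classes in $\mathrm{Sel}$ and $\mathrm{Sel}^*$ vanish over $N$. Suppose that*
$$R(\alpha)\cap N=R\quad\text{for every root }\alpha\text{ of }ds .$$
*Then $C_A(\mu(\tau),d(\tau))$ has a rational point for some $\tau\in\mathbb Q$.*

**Proof.** Let $P_1,\dots,P_r$ be the monic irreducible factors of $ds$. Choose a finite set $S$ as in 3.1, containing the divisors of $6\delta$. We require that, outside $S$,

- the structure $\mathscr W$ is unramified;
- the polynomials $\mu,d,s$ are integral, and $d,s$ have unit leading coefficients;
- the product $\prod P_i$ has separable reduction.

*First step.* Primes with prescribed Frobenius.

Let $\sigma\in\mathrm{Gal}(N/R)$ and let $\alpha$ be a root of $P_i$. By assumption, $\sigma$ extends to an automorphism of $\overline{\mathbb Q}$ fixing $\alpha$. By Chebotarev's theorem, there are infinitely many primes with Frobenius $\sigma$ in $N$ modulo which $P_i$ has a root.

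*Second step.* A minimal structure.

The group $\mathrm{Gal}(RK/\mathbb Q)$ has a central element that is trivial on $R$ and non-trivial on $K$. It acts as $-1$ on both $M$ and $M^*$. Hence, restriction to $RK$ is injective on $H^1(\mathbb Q,M)$ and on $H^1(\mathbb Q,M^*)$. Independent Selmer classes therefore give independent homomorphisms $\mathrm{Gal}(N/RK)\to\mathbb Z/3\mathbb Z$.

Let $\mathscr P$ and $\mathscr P^*$ consist of the primes outside $S$ that split completely in $RK$ and modulo which $d$, respectively $s$, has a root. By the first step, Lemma 2.8 applies.

At each prime $q$ it provides, choose $\tau_q\in\mathbb Z_q$ with $(ds)(\tau_q)\ne0$ that reduces to such a root. Then $q\nmid\mu(\tau_q)$, as $d$ and $s$ are coprime modulo $q$. By Lemma 2.4.c) and d), $\tau_q$ realizes the modified local condition. Add these primes to $S$.

*Third step.* Adjusting quadratic characters.

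Put $e_i=\delta$ if $P_i\mid d$, and $e_i=-3\delta$ if $P_i\mid s$. By the first step, there are distinct large primes $q_1,\dots,q_r\notin S$ that split in $R$, are inert in $K$, and are such that $P_i$ has a root modulo $q_i$.

Both $\delta$ and $-3\delta$ are non-residues modulo $q_i$. Thus, $H^1(\mathbb Q_{q_i},M)=0$, and the choice of $\tau_{q_i}$ does not affect the structure. Add these primes to $S$.

We may choose $\tau_{q_i}$ such that $P_j(\tau_{q_i})$ is a unit for $j\ne i$, while $P_i(\tau_{q_i})$ has valuation $0$ or $1$, as we please. In this way, we arrange that the Hilbert symbols satisfy
$$\prod_{p\in S}(e_i,P_i(\tau_p))_p=-1\qquad(i=1,\dots,r).$$

*Fourth step.* Conclusion.

Choose $\tau$ as in 3.1, with all $P_i(\tau)>0$. By Hilbert reciprocity, $e_i$ is a non-residue modulo $\ell_i$. Moreover, $\ell_i$ divides only one of $d(\tau)$ and $s(\tau)$.

Lemma 2.4.a) and b) now show that $W_p(\mu(\tau),d(\tau))=H^1_{\rm ur}$ for every $p\notin S$, including the $\ell_i$. For $p\in S$, the local conditions are those prescribed. The structure is minimal, and Proposition 2.7 applies. $\square$

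**3.3. Example.** Let $\mu\ne0$ be a linear form and $d$ a cubic form in two variables, such that the cubic surface
$$\mathrm N_A(\theta+\mu)+d=0$$
is non-singular. It has a Galois invariant pair of Steiner trihedra. Suppose that $\sqrt\delta$ does not lie in the field $R$ generated by $\omega$ and the roots of $ds$. Then Schinzel's hypothesis implies the Hasse principle for this surface.

Indeed, a common root of $d$ and $s$ gives a rational point. If there is none, Proposition 3.2 applies, its condition on the roots being trivially fulfilled.

## 4. Polar quadrics

In this section, the base field is algebraically closed. It has characteristic zero, except that 4.2.i) and 4.3.a) hold in every characteristic other than 2 and 3.

**4.1. Notation.** Let $F$ be a non-singular cubic form on a vector space $V$ of dimension $n$, and $X\subset\mathbf P(V)$ its zero set. Let $T$ be the symmetric trilinear form with $T(x,x,x)=F(x)$. An element $\sigma\in\mathrm{Sym}^2V$ is called *apolar* if $T(\sigma,\cdot)=0$.

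For $v\ne0$, put
$$H_v:=T(v,\cdot,\cdot),\qquad h(v):=\det H_v,\qquad v^\perp:=\ker T(v,v,\cdot).$$
The restriction $q_v$ of $H_v$ to $v^\perp$ defines a quadric $Q_v\subset\mathbf P(v^\perp)$. Put $Z_v:=X\cap Q_v$.

If $F(v)\ne0$, then $H_v\cong\langle F(v)\rangle\perp q_v$. If $F(v)=0$ and $h(v)\ne0$, then $q_v$ has radical $\langle v\rangle$.

We identify lines with two-dimensional subspaces of $V$. A *flag* is a pair $(v,L)$ such that $F(v)\ne0$ and $L$ is a line on $Q_v$. For a flag,
$$F(\zeta v+y)=F(v)\zeta^3+F(y)\qquad(y\in L).$$

**4.2. Facts.** i) *The map $\gamma\colon\mathbf P(V)\to\mathbf P(V^*)$, $x\mapsto T(x,x,\cdot)$, is finite. Hyperplane sections of $X$ have only finitely many singular points.*

ii) *The pairs $(v,x)$ with $vx$ apolar form a variety of dimension at most $n$. Hence, the vectors $v$ with $\operatorname{rk}H_v\le r$ form a variety of dimension at most $r$.*

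iii) *The form $h$ does not vanish identically on $X$.*

**Proof.** These are well known, cf. [HB1]. For i), the partial derivatives of $F$ have no common zero. In ii), we have a cone meeting the diagonal only at the origin. For iii), $\gamma|_X$ is finite and hence generically an immersion. $\square$

**4.3. Lemma.** *Let $n=7$.*

a) *If $\operatorname{rk}q_v\ge5$, then $Z_v$ is an integral threefold.*

b) *Let $\operatorname{rk}q_v=6$. The lines on $Q_v$ on which $F$ is the cube of a linear form, possibly zero, have codimension at least two among all lines on $Q_v$.*

c) *The flags with $h(v)\ne0$ are dense among all flags.*

**Proof.** a) The homogeneous coordinate ring of $Q_v$ is factorial. If the assertion failed, then $F|_{v^\perp}=lq+l'q_v$ for linear forms $l,l'$ and a quadratic form $q$. The hyperplane section would be singular along $l=l'=q=q_v=0$. This set has positive dimension in $\mathbf P^5$, contradicting 4.2.i).

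b) On a component of $\operatorname{Sing}Z_v$, one has $\nabla(F|_{v^\perp})=\lambda\nabla q_v$ for a regular section $\lambda$ of $\mathscr O(1)$. By 4.2.i), $\lambda$ has finitely many zeroes. Thus, $\dim\operatorname{Sing}Z_v\le1$.

By Kleiman's transversality theorem, a general plane of either family on $Q_v$ meets $X$ in a non-singular cubic curve. In such a plane, $F$ is a cube on only nine lines.

The variety of lines on $Q_v$ is the point-plane incidence variety in $\mathbf P^3\times\mathbf P^3$. The lines in a fixed plane form a fibre of one of its two projections. A divisor meets all the fibres of at least one projection in positive dimension. The assertion follows.

c) Flags are defined by five equations in an open subset of $V\times\mathrm{Gr}(2,V)$. Hence, each component has dimension at least 12.

Let $\operatorname{rk}H_v=r\le6$, so that $\operatorname{rk}q_v=r-1$. The lines on $Q_v$ form a family of dimension 5 if $r\ge4$, and at most 8 otherwise. By 4.2.ii), these flags form a variety of dimension at most 11. $\square$

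**4.4. Definition.** Let $L$ be a line and $g:=F|_L$. Put
$$B_L:=\{z\in X\mid T(z,L,L)=T(z,z,L)=0\}.$$
If $g$ is separable, let $U_L$ be the space of all $z$ such that $H_z|_L$ is a multiple of the Hessian of $g$. Put
$$Y_L:=\{z\in\mathbf P(U_L)\mid T(z,z,L)=0\}.$$
If $(v,L)$ is a flag, then $v\in Y_L$.

**4.5. Proposition.** *Let $n=7$. For a general line $L$, the surface $Y_L$ is a non-singular intersection of two quadrics in $\mathbf P^4$.*

**Proof.** Choose a basis $v_1,v_2$ of $L$ in which $g$ is diagonal. The conditions $v_3\in Y_L$ and those on $v_1,v_2$ together amount to the six equations
$$T(v_i,v_i,v_j)=0\qquad(i\ne j).$$
By generic smoothness, it suffices to show that their differentials on $V^3$ are independent when $L$ is general.

Put $a_i=F(v_i)$ and $m=T(v_1,v_2,v_3)$. As $a_1a_2\ne0$, the vectors $v_1,v_2,v_3$ span a plane $\Pi$. A non-trivial relation with coefficients $\lambda_{ij}$ means that the three tensors
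$$\sigma_i:=\sum_{j\ne i}(2\lambda_{ij}v_iv_j+\lambda_{ji}v_j^2)$$
are apolar. Evaluating $T(\sigma_i,\cdot)$ at $v_j$ gives
$$2m\lambda_{ik}+a_j\lambda_{ji}=0\qquad(\{i,j,k\}=\{1,2,3\}).$$

Suppose $m=0$. Then $\lambda_{1i}=\lambda_{2i}=0$, and $\sigma_1,\sigma_2$ are multiples of $v_3^2$. As $F$ is non-singular, they vanish, and the relation is trivial.

Hence, $m\ne0$. The equations now force $a_1a_2a_3=-8m^3$, so that $X\cap\Pi$ is a triangle. They also show that $\lambda_{12}\lambda_{23}\lambda_{31}\ne0$ or $\lambda_{21}\lambda_{32}\lambda_{13}\ne0$. Since $\sigma_i$ has no term $v_i^2$, two of the $\sigma_i$ are linearly independent.

The tensors $\sigma\in\mathrm{Sym}^2\Pi$ with $T(\sigma,\Pi)=0$ are spanned by the squares of the three vertices of the triangle. Two independent ones being apolar, the vertices have the same image under $\gamma$. By 4.2.i), such planes form a family of dimension at most 5. The lines in them form a family of dimension at most 7, while $\dim\mathrm{Gr}(2,V)=10$. $\square$

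**4.6. Proposition.** *Let $n=7$ and $x\in X$ with $h(x)\ne0$. For a general $y\in x^\perp$ and $L=\langle x,y\rangle$, the six equations defining $B_L$ meet transversally in twelve points.*

**Proof.** The degrees of the equations are $1,1,1,2,2,3$. We may assume $T(x,y,y)\ne0$, which implies $B_L\cap L=\emptyset$.

Suppose that, for general $y$, the differentials are dependent at some $z\in B_L$. Then a non-zero tensor
$$\alpha x^2+2\beta xy+\beta' y^2+2z(ax+by)+\kappa z^2$$
is apolar. Evaluation at $x$, and then at $y$, gives $\beta'=\beta=0$.

By generic smoothness, we may assume that every first order variation $\dot y\in x^\perp$ lifts to a variation $(\dot y,\dot z)$ preserving the six equations. Combine the linearized equations using the relation above. The terms in $\dot z$ cancel, and what remains is
$$b\,T(z,z,\dot y)=0\qquad\text{for all }\dot y\in x^\perp .$$

If $b\ne0$, then $\gamma(z)=\gamma(x)$. If $b=0$, then $\alpha x^2+2axz+\kappa z^2$ is apolar. Here, $\kappa\ne0$ since $h(x)\ne0$. Completing the square shows that $\gamma(z+\frac a\kappa x)=\gamma(x)$.

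In both cases, $z$ is congruent modulo $x$ to one of the finitely many points $z'\ne x$ in the fibre of $\gamma$ through $x$. But then $T(z',x,y)=0$. As $h(x)\ne0$, this is a non-trivial linear condition on $y\in x^\perp$. A general $y$ satisfies none of these conditions. $\square$

## 5. Cubic forms in seven variables

**5.1. Fact** (Ekedahl's sieve [Ek]). *Let $W\subset\mathbf A^m_{\mathbb Q}$ be closed of codimension at least two, and $\Sigma$ a sufficiently large finite set of primes. Let non-empty open subsets of $\mathbb Q_p^m$, for $p\in\Sigma$, and a non-empty open cone in $\mathbb R^m$ be given. Then there is a point of $\mathbb Z[1/\Sigma]^m$ in all these sets whose reduction avoids $W$ for every $p\notin\Sigma$.*

**5.2. Proposition.** *Let $F$ be a non-singular cubic form over $\mathbb Q$ in seven variables having a non-trivial zero over every $\mathbb Q_p$. Then there is a rational flag $(v,L)$ with the following properties.*

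i) *The plane cubic $X\cap\langle v,L\rangle$ is non-singular and has points over every $\mathbb Q_p$.*

ii) *$Y_L$ is a del Pezzo surface of degree four.*

iii) *$B_L$ consists of twelve reduced points. The field $R$ generated by these points and $\omega$ does not contain $\sqrt{\operatorname{disc}(F|_L)}$.*

**Proof.** *First step.* An auxiliary prime.

Choose $x,y$ as in Proposition 4.6, over a number field that contains $\omega$ and the twelve points. Choose $w$ with $T(x,x,w)\ne0$. Let $p_1$ be a large prime splitting completely in this field, and consider the $p_1$-adic line
$$L_1:=\langle x+p_1w,\ y\rangle .$$
For $L$ near $L_1$, the discriminant of $F|_L$ has odd valuation and $F|_L$ has a root over $\mathbb Q_{p_1}$. By Hensel's lemma, $B_L$ consists of twelve $\mathbb Q_{p_1}$-points. Every rational line near $L_1$ therefore satisfies iii).

Near a point of $B_{L_1}$, the curve $T(z,L_1,L_1)=T(z,z,L_1)=0$ is smooth and transversal to $X$. This provides a $p_1$-adic flag at which the variety of flags is smooth over $\mathrm{Gr}(2,V)$. By Lemma 4.3.c) and Proposition 4.5, we may move it slightly so that $h(v)\ne0$ and ii) holds. Fix a small neighbourhood of this flag. It projects to an open set of vectors $v$.

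*Second step.* Local vectors.

Call $v\in\mathbb Q_p^7$ *admissible* if $F(v)h(v)\ne0$, the form $q_v$ has Witt index at least two, and $Z_v$ has a smooth $\mathbb Q_p$-point. This is an open condition. We claim that admissible vectors exist for every $p$.

As $X(\mathbb Q_p)$ is Zariski dense, there is $x\in X(\mathbb Q_p)$ with $h(x)\ne0$. The form $q_x$ has rank five, so the $\mathbb Q_p$-points are Zariski dense in $Q_x$. By Lemma 4.3.a), one of them, $w$, satisfies $F(w)\ne0$.

Put $v=x+\lambda w$ for small $\lambda\ne0$. Then $F(v)=\lambda^3F(w)$ and $x\in Z_v$. The linear forms $T(x,x,\cdot)$ and $T(v,x,\cdot)$ are independent and vanish at $v$, whereas $T(v,v,v)\ne0$. Hence, $x$ is a smooth point of $Z_v$.

Up to squares, $-\det q_v=-\lambda F(w)h(x)$. Choose $\lambda$ so that this is a non-square. A six-dimensional $p$-adic form with this property has Witt index two.

*Third step.* The rational vector $v$.

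Put $W:=\{F=h=0\}\cup\{\operatorname{rk}H_v\le5\}\subset\mathbf A^7$. By 4.2, it has codimension at least two. Outside $W$, one has $\operatorname{rk}q_v\ge5$.

The set $\mathbb R^7\setminus W$ is connected. Consider its open subsets on which $q_v$ has at least four positive, respectively four negative, squares. They are disjoint and are interchanged by $v\mapsto-v$, so they cannot cover it. Consequently, there is an open cone on which $q_v$ has Witt index at least two.

Let $\Sigma\ni p_1$ be large. By Fact 5.1, choose $v$ in this cone and in the open set of the first step, admissible at the other $p\in\Sigma$, and avoiding $W$ modulo all $p\notin\Sigma$.

Then $v$ is admissible at every $p\notin\Sigma$, too. Indeed, $q_v$ has a unimodular subform of rank five. Further, the reduction of $Z_v$ is geometrically integral by Lemma 4.3.a). It has a smooth $\mathbb F_p$-point by the Lang–Weil bound, which is uniform in $v$.

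By the Hasse–Minkowski theorem, $Q_v$ contains a rational line. Thus, its variety of lines has an open subset isomorphic to $\mathbf A^5_{\mathbb Q}$, over which the lines have a basis depending polynomially on the coordinates.

*Fourth step.* The rational line $L$.

Let $p\ne p_1$. The $\mathbb Q_p$-lines on $Q_v$ through a smooth $\mathbb Q_p$-point of $Z_v$ span the tangent space of $Q_v$. Hence, one of them is transversal to $X$ at that point. We obtain an open set of $p$-adic lines meeting $X(\mathbb Q_p)$.

Apply Fact 5.1 to $\mathbf A^5$ and the subset described in Lemma 4.3.b). Take a large set $\Sigma'\supseteq\Sigma$, outside which $F(v)$ is a unit. At $p\in\Sigma'$, use the open sets just found, and at $p_1$ that of the first step.

For $p\notin\Sigma'$, the reduction of $g=F|_L$ is not a cube. Either it has a simple rational root, or the curve $F(v)\zeta^3+g=0$ has good reduction. In both cases, there is a $\mathbb Q_p$-point. This proves i), while ii) and iii) were ensured in the first step. $\square$

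**5.3. Proof of Theorem 1.3.** *First step.* Reduction to $n=7$.

Let $n>7$. Choose a six-dimensional subspace $V_0$ on which $F$ is non-singular. Then $F|_{V_0}$ has $p$-adic zeroes for almost all $p$. For each remaining prime, choose a zero $x_p\notin V_0\otimes\mathbb Q_p$ with $V_0\not\subseteq x_p^\perp$.

Let $x$ be a general rational vector close to the $x_p$. By Bertini's theorem and the implicit function theorem, $F$ is non-singular and everywhere locally soluble on $V_0\oplus\mathbb Qx$.

*Second step.* The Cayley–Salmon form.

Let $n=7$, and take $(v,L)$ and $R$ as in Proposition 5.2. We may assume that $g=F|_L$ is irreducible. Let $A$ be the cubic field it defines. Since $\omega\in R$ and $\sqrt\delta\notin R$, the assumptions of 2.1 hold.

Every two-dimensional subspace of $A$ is of the form $\lambda A^0$. After scaling $F$, we may therefore identify $(L,g)$ with $(A^0,\mathrm N_A)$. One has
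$$\mathrm N_A(\theta+\mu)=\mathrm N_A(\theta)+e(\theta)\mu+\mu^3,$$
for $e$ a non-zero multiple of the Hessian of $g$.

On $U_L$, define a linear form $\mu$ by $3H_z|_L=\mu(z)e$. Put $s:=F$ and $d:=F-\mu^3$. For $z\in Y:=Y_L$, we then have
$$F(\theta+\zeta z)=\mathrm N_A(\theta+\mu(z)\zeta)+d(z)\zeta^3. \tag{3}$$
Moreover, $U_L\cap L=0$, as $g$ is separable. It thus suffices to find $z\in Y(\mathbb Q)$ such that $C_A(\mu(z),d(z))$ has a rational point.

Let $\mathscr W:=(W_p(0,F(v)))_p$ be the local structure at $z=v$. By 5.2.i), $\xi\in\mathrm{Sel}$. Fix a Galois number field $N\supseteq RK$ over which all classes in $\mathrm{Sel}$ and $\mathrm{Sel}^*$ vanish.

*Third step.* The degenerate locus.

Let $D\subset Y$ be given by $ds=0$. We claim that its geometric components are defined over $R$.

Each component meets the hyperplane $\mu=0$, necessarily in a point of $B_L$. By 5.2.iii), the curves $s=0$ and $d=0$ are both smooth at such a point. Hence, each of these two curves has exactly one component through it, and that component is defined over $R$.

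*Fourth step.* A conic bundle.

By the theorem of Salberger and Skorobogatov [SS], $Y(\mathbb Q)$ is dense in its Brauer–Manin set. In particular, it is Zariski dense.

Let $v'\in Y(\mathbb Q)$ be general. The hyperplanes tangent at $v'$ make the blow-up of $v'$ into a conic bundle $\pi\colon\widetilde Y\to\mathbf P^1$. All components of fibres map to curves through $v'$. The singular points of the fibres are the images of $v'$ under five involutions of $Y_{\overline{\mathbb Q}}$. As $v'$ is general, $D$ contains no component and no singular point of a fibre.

Choose a finite set $\Sigma$ of primes, outside which these properties persist modulo $p$, the structure $\mathscr W$ is unramified, $p\nmid6\delta$, and $p>30$. We also require that $\mathrm{Br}(Y)$ has constant evaluation on $Y(\mathbb Q_p)$ for $p\notin\Sigma$.

Consider the rational points close to $v$ at $\Sigma\cup\{\infty\}$. They are dense in any finite product of sets $Y(\mathbb Q_p)$ with $p\notin\Sigma$. Hence, they do not form a thin set [Se, Theorem 3.5.3]. On the other hand, preimages of thin sets under $\pi$ are thin, the generic fibre being geometrically integral.

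By Hilbert's irreducibility theorem, we can therefore choose such a point $y$ so that its fibre $\Gamma$

- is smooth and avoids $B_L$;
- meets each geometric component of $D$ in a scheme that is irreducible over $N$.

*Fifth step.* Conclusion.

Since $y\in\Gamma(\mathbb Q)$, we have $\Gamma\cong\mathbf P^1_{\mathbb Q}$. Choose a coordinate $\tau$ such that $\infty\notin D\cup\{y\}$. Then $\mu,d,s$ become polynomials in $\tau$. Here, $d$ and $s$ are non-constant. They are coprime, as $\Gamma$ avoids $B_L$. By the third and fourth steps, $R(\alpha)\cap N=R$ for every root $\alpha$ of $ds$.

It remains to realize $\mathscr W$ by local points of $\Gamma$. For $p\in\Sigma$, the point $y$ does this.

For $p\notin\Sigma$, Lemma 2.4 shows that any point at which $ds$ is a unit will do. If $y$ reduces to a singular point of the reduction of $\Gamma$, then $y$ itself has this property. Otherwise, its reduction lies on a component isomorphic to $\mathbf P^1_{\mathbb F_p}$. This component meets $D$ in at most 24 points. We lift a smooth point off $D$ by Hensel's lemma.

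Proposition 3.2 and formula (3) now yield a non-trivial rational zero of $F$. $\square$

## 6. Cubic forms in six variables

For $n=6$, a general quadric $Q_v$ contains a rational line only if a certain quaternion algebra splits. The sieve used above does not achieve this. It turns out that linear algebra does.

**6.1. Proposition.** *Let $F$ be a non-singular cubic form over $\mathbb Q$ in six variables. The vectors $v\in\mathbb Q^6$ for which $H_v$ is hyperbolic are Zariski dense.*

**Proof.** Let $x,a$ be rational vectors with $h(x)\ne0$. Solve the linear system
$$T(x,z,\cdot)=T(a,a,\cdot)$$
for $z$, and put $\Pi=\langle x,a,z\rangle$. As $xz-a^2$ is apolar, the conditions $T(v,\Pi,\Pi)=0$ have rank at most five. Thus, they have a rational solution $v\ne0$.

We claim that, for general $(x,a)$, the space $\Pi$ is three-dimensional and $[v]$ is unique, and that $(x,a)\mapsto[v]$ is dominant. This implies the assertion. It may be checked over $\overline{\mathbb Q}$.

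Let $J$ be the variety of pairs $([v],\Pi)$ such that $h(v)\ne0$ and $\Pi$ is maximal isotropic for $H_v$. Its components have dimension 8 and dominate $\mathbf P(V)$.

Suppose that $\mathrm{Sym}^2\Pi$ contains a non-zero apolar tensor $yy'$. By 4.2.ii), the pair $([y],[y'])$ varies in dimension at most 4. The forms $T(y,y,\cdot)$ and $T(y',y',\cdot)$ are independent, for otherwise a non-zero square would be apolar. Hence, $[v]$ lies in a $\mathbf P^3$. Given $v,y,y'$, there are two choices for $\Pi$. These pairs therefore have dimension at most 7.

At a general point of $J$, every non-zero apolar tensor in $\mathrm{Sym}^2\Pi$ thus has rank three. Such a tensor exists, since $T(v,\Pi,\Pi)=0$. It is unique up to scaling, since a pencil of conics has a degenerate member. In particular, $\Pi$ determines $[v]$.

The bases $(x,a,z)$ of $\Pi$ with $xz-a^2$ apolar form a four-dimensional family. Altogether, we obtain a 12-dimensional family of triples.

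Now consider the variety of all triples with $xz-a^2$ apolar. The part on which $h(x)\ne0$ is irreducible of dimension 12. If $H_x$ has corank $r>0$, then $x$ varies in dimension at most $6-r$. The vector $a$ is a zero of $r$ independent partial derivatives of $F$, so it varies in dimension $6-r$. Finally, $z$ varies in dimension $r$. The total is less than 12.

Hence, our family is dense in the part $h(x)\ne0$, and the claim follows. $\square$

**6.2. Lemma.** *Let $n=6$ and let $v$ be general. Then $\operatorname{disc}(F|_L)$ has a simple zero on the variety of lines $L\subset Q_v$.*

**Proof.** On $\{Fh\ne0\}$, this is an open condition. It suffices to find one such $v$ over $\overline{\mathbb Q}$.

Choose $x\in X$ with $h(x)\ne0$. Then $Q_x$ is a cone over a non-singular quadric surface, on which $F$ induces a form of bidegree $(3,3)$. This form is not a cube. Otherwise, $F|_{x^\perp}=l^3+l'q_x$ would be singular along a curve. Hence, on some line of a ruling, $F$ is not a cube.

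On that line, choose a general vector $w$, and $z_0\neq0$ with $T(w,w,z_0)=0$. Then
$$F(w)\ne0,\qquad T(w,z_0,z_0)\ne0,\qquad T(x,z_0,z_0)=0 .$$
Put $U:=\{z\in x^\perp\mid T(x,w,z)=T(w,w,z)=0\}$. The form $q_x$ has rank two on $U$, and $z_0\in U$. Therefore, the function
$$\lambda(z):=-T(w,z,z)/T(x,z,z)$$
is non-constant on $U$. Choose $z\in U$ such that $T(x,z,z)\ne0$ and $v:=w+\lambda(z)x$ satisfies $h(v)\ne0$.

One checks directly that $F(v)=F(w)$ and that $(v,\langle x,z\rangle)$ is a flag. Its line meets $X$ at $x$ with multiplicity exactly two. As in the second step of 5.2, $x$ is a smooth point of $Z_v$.

Since $Q_v$ is homogeneous, we can move the line within $Q_v$ so that $x$ leaves $X$ to first order. The discriminant then changes to first order. $\square$

**6.3.** The theorem of Heath-Brown and Moroz [HM] is the following. Let $f$ be an irreducible integral binary cubic form. Let $P$ be the primitive polynomial obtained by dividing $f(a_1+mx,\ a_2+my)$ by its content, for integers $a_1,a_2$ and $m\geq1$. If $P$ has no fixed prime divisor, then $P(\mathbb Z^2)$ contains infinitely many primes.

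**6.4. Proof of Theorem 1.4.** *First step.* A cubic surface.

By Bertini's theorem, we may assume $n=6$. Proposition 6.1 provides a general rational $v$ with $H_v$ hyperbolic. Intersecting a maximal isotropic subspace with $v^\perp$, we find a rational line on $Q_v$. Hence, the variety of lines on $Q_v$ is rational.

By Lemma 6.2 and Hilbert's irreducibility theorem, there is a rational flag $(v,L)$ such that neither $\operatorname{disc}g$ nor $-3\operatorname{disc}g$ is a square, for $g=F|_L$. Put $c:=F(v)$. We look for a point with $w\ne0$ on the non-singular cubic surface
$$g(\theta)+cx^3-tw^3=0 .$$
If $g$ is reducible, this surface has a rational point. Its rational points are then Zariski dense [Ko], and we are done for every $t$.

Otherwise, write $g=a\,\mathrm N_A|_{A^0}$. Let $\Sigma$ consist of the divisors of $6\delta$ and the primes at which $a$ or $c$ is not a unit. Let $t$ be as in the theorem. We may assume that $t/c$ is not a rational cube. Then
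$$d(x,w):=(cx^3-tw^3)/a$$
is irreducible. It suffices to find $x$ and $w\ne0$ such that $C_A(0,d(x,w))$ has a rational point. Indeed, such a point has $\zeta\ne0$.

*Second step.* A minimal structure.

Let $S$ consist of $\Sigma$ and the primes at which $t$ is not a unit.

For $p\in\Sigma$, the form $d$ has a simple $p$-adic zero and hence takes all small values. Choose $(x_p,w_p)\in\mathbb Z_p^2$ with $\xi\in W_p(0,d(x_p,w_p))$. For $p\in S\setminus\Sigma$, the pair $(1,0)$ has this property. Outside $S$, take the unramified conditions. This gives a local structure with $\xi\in\mathrm{Sel}$.

Let $\mathscr P$ and $\mathscr P^*$ consist of the primes $q\equiv2\pmod3$ modulo which $\delta$, respectively $-3\delta$, is a residue. Restriction embeds $\mathrm{Sel}$ into the group of cubic characters of $K$. The 3-extension they define is linearly disjoint from $K(\omega)\neq K$. The same holds for $\mathrm{Sel}^*$ over $\mathbb Q(\sqrt{-3\delta})$. By Chebotarev's theorem, Lemma 2.8 applies.

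At a large prime $q\equiv2\pmod3$, the form $d$ has a simple root. We may thus choose $(x_q,w_q)\in\mathbb Z_q^2$ with $\nu_q(d(x_q,w_q))=1$. By Lemma 2.4.c) and d), this realizes the modified conditions. Add the primes provided by Lemma 2.8 to $S$.

*Third step.* The last prime.

Put $d_0:=\prod_{p\in S}p^{\nu_p(d(x_p,w_p))}$. On a sufficiently small congruence class around the $(x_p,w_p)$, the quotient $d/d_0$ is an integral polynomial with values prime to $S$. It has no fixed prime divisor outside $S$, since $d(1,0)$ is a unit there.

By 6.3, there are integers $x$ and $w\ne0$ in this class such that
$$d(x,w)=d_0\ell$$
for a large prime $\ell$.

The quadratic Dirichlet characters of $\mathbb Q(\sqrt\delta)$ and $\mathbb Q(\sqrt{-3\delta})$ are independent characters of $\prod_{p\in S}\mathbb Z_p^*$. Multiplying $(x_p,w_p)$ by a unit $u_p$ leaves the local condition unchanged and multiplies the prescribed class of $\ell$ by $u_p^3$. We may therefore arrange in advance that $\delta$ and $-3\delta$ are both non-residues modulo $\ell$.

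By Lemma 2.4, $W_p(0,d_0\ell)=H^1_{\rm ur}$ for all $p\notin S$. The structure is minimal, and Proposition 2.7 completes the proof. $\square$
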